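\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\CL}{\tilde L^\infty_\beta(B^s_{2,1})}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}

\begin{document}

\title[Nonuniqueness for the Boltzmann equation with small data]{Nonuniqueness for the Boltzmann equation with small data in supercritical Chemin--Lerner type spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Boltzmann equation in $\R^3$ for hard spheres and cutoff hard potentials. Duan and Sakamoto proved that perturbations of a Maxwellian which are small in $\CL$, $s\ge 3/2$, have unique global solutions, and left open whether there is a breakdown for smaller $s$. We show that uniqueness itself is lost below the scaling exponents. For every $s<1/2$ and $p<3$ there is a perturbation, arbitrarily small in $\CL$, in $L^p$ and in relative entropy, from which a continuum of global solutions issues. These solutions satisfy the local conservation laws and the entropy inequality, stay close to the Maxwellian, and have bounded density at positive times. Each of them is a limit of bounded solutions whose smooth data converge in norm. Near vacuum, the same construction shows that the exponent in the known $L^3$ theory cannot be lowered. The datum consists of jets which never meet but amplify a vanishing seed by a chain reaction. The proof combines a finite expansion of the jets, an explicit subsolution of the adjoint equation, and an $L^1$--$L^\infty$ estimate.
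\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting of problem}
The subject of this paper is the Cauchy problem
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q^+(F,F)-\nu[F]F,\qquad F(0)=F_0\ge0,
\end{equation}
with $x,v\in\R^3$. The gain term and the collision frequency are
\[
Q^+(f,g)(v)=\iint|v-v_*|^\gamma f(v')g(v'_*)\,d\sigma dv_*,\qquad
\nu[f](v)=\int|v-v_*|^\gamma f(v_*)\,dv_*,
\]
where $d\sigma$ is the uniform probability measure on $\mathbb S^2$ and
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
We assume $0<\gamma\le1$. The value $\gamma=1$ gives hard spheres. In the notation of \cite{DS} the angular kernel is $b_0=|\cos\theta|/2\pi$. Note that $Q^+$ is symmetric in $f$ and $g$.

Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$. The relative entropy and its dissipation are
\begin{align*}
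\mathscr H(F)&=\iint\Big(F\log\frac FM-F+M\Big)dxdv,\\
\mathscr D(F)&=\frac14\int|v-v_*|^\gamma(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\sigma dv_*dvdx .
\end{align*}

By a \emph{solution} on $[0,T_*)$ we mean a nonnegative $F\in C([0,T_*);L^1_{loc}(\R^6))$ which satisfies \eqref{BE} in distributions, and for which
\[
\jb v^3F,\qquad \jb v^2Q^+(F,F),\qquad \jb v^2\nu[F]F
\]
are integrable on $(0,t)\times B\times\R^3$ for every $t<T_*$ and every ball $B$. Such an $F$ is a mild and a renormalized solution, and it conserves mass, momentum and energy locally. We call it \emph{bounded} if $\jb v^4e^{|v|^2/4}F$ is bounded on compact time intervals. A datum has at most one bounded solution; see the Appendix.

\subsection{Main results}
Write $F_0=M+M^{1/2}f_0$. Duan and Sakamoto \cite{DS} proved that \eqref{BE} has a unique global solution near $M$ if $f_0$ is small in the Chemin--Lerner type space $\CL$, with $s\ge3/2$ and $\beta>\gamma+3/2$. The norm is recalled in Section~\ref{S2}. They left open whether solutions break down when $s<3/2$. Our main result shows that for $s<1/2$ a small datum need not determine the solution.

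\begin{thm}\label{T1}
Let $0<\gamma\le1$, $s<1/2$, $2\le p<3$, $\beta\ge0$ and $\varepsilon>0$. There is a datum $F_0=M+M^{1/2}f_0\ge0$, with $f_0$ smooth for $x\ne0$ and zero for $|x|\ge\varepsilon$, such that
\begin{equation}\label{small}
\|f_0\|_{\CL}+\|\jb v^\beta f_0\|_{L^1\cap L^p}+\mathscr H(F_0)\le\varepsilon,
\end{equation}
and for which \eqref{BE} has global solutions $F_\lambda$, $1\le\lambda\le2$, no two of which agree on the time interval $(0,\varepsilon)$. Each $F_\lambda$ has the following properties.
\begin{enumerate}
\item[(i)] For all $t\ge0$, $\ \mathscr H(F_\lambda(t))+\int_0^t\mathscr D(F_\lambda)\,d\tau\le\mathscr H(F_0)$.
\item[(ii)] For all $t>0$,
\[
\|\jb v^\beta(F_\lambda(t)-M)\|_{L^2\cap L^p}\le\varepsilon,\qquad
\int\jb v^\beta F_\lambda(t,x,v)\,dv\le C\Big(1+\frac1{t+|x|}\Big).
\]
\item[(iii)] $F_\lambda$ is the limit in distributions of global bounded solutions with smooth data $M+M^{1/2}f_0^m$, where $f_0^m\to f_0$ in both norms appearing in \eqref{small}.
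\end{enumerate}
\end{thm}

Applying (iii) with two values of $\lambda$ gives the following.

\begin{cor}\label{C1}
Let $s<1/2$ and $T_*>0$. Let $\mathcal U$ be any neighbourhood of $0$ in the set of $f_0\in\CL$ with $M+M^{1/2}f_0\ge0$. No continuous map from $\mathcal U$ to $\mathcal D'((0,T_*)\times\R^6)$ extends the map which sends a smooth datum to its bounded solution.
\end{cor}

The construction also works without the Maxwellian.

\begin{thm}\label{T2}
Let $0<\gamma\le1$, $2\le p<3$, $\beta\ge0$ and $\varepsilon>0$. There is a compactly supported $F_0\ge0$ for which \eqref{BE} has a continuum of solutions on a common time interval, all satisfying $\sup_t\|\jb v^\beta F(t)\|_{L^1\cap L^p}\le\varepsilon$. Each is a limit of bounded solutions whose smooth data converge to $F_0$ in this norm.
\end{thm}

\subsection{Remarks on the results}
First, the exponents $s=1/2$ and $p=3$ are those of the symmetry $F\mapsto\Lambda F(\Lambda t,\Lambda x,v)$, so the theorems cover the whole supercritical range. For the same kernels, He, Jiang, Kuo and Liang \cite{HJKL} proved existence, uniqueness in a Strichartz class, and Lipschitz dependence for data which are small in a weighted $L^3_{x,v}$ and belong to a weighted $L^{15/8}_{x,v}$. By Theorem~\ref{T2}, their exponent $3$ cannot be lowered.

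Second, the solutions only just fail to be unique. The classical weighted $L^1$ estimate for the difference of two solutions closes when $\sup_x\int\jb v^3F\,dv$ is integrable in time. The bound in (ii) misses this by a logarithm. By (iii), smoothing the datum does not select a solution either.

Third, we describe the mechanism. We remove the Maxwellian from a small ball. In its place we put, at each scale $\ell=R^{-n}$, two interleaved stacks of thin layers which move with velocities close to $\pm e_1$. These \emph{jets} have density about $K/\ell$, with $K$ large, and they never meet. A stray particle which hits a jet produces two stray particles. Each scale therefore multiplies the number of strays by $e^{cK}$, and a seed which vanishes in the limit can have a visible effect. The jets also produce strays by colliding with themselves, and this noise is amplified in the same way. The main difficulty is to suppress it while keeping the thermal speed of the jets as large as $\ell^\delta$, with $\delta$ arbitrarily small. It is this choice that brings the datum up to the critical exponents.

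Fourth, we state what is not proved. The datum is small in $\CL$, but the solutions are controlled in the norms of (ii), and we do not show that they keep their Besov regularity. We make no claim for $1/2\le s<3/2$, or for $\gamma\le0$, where collisions inside a cold jet are not perturbative. We do not construct a singularity from smooth data.

\subsection{Known results}
Global solutions near a Maxwellian go back to Ukai \cite{U}. Besov spaces of index $3/2$ were brought to the problem in \cite{DLX} and \cite{DS}, and bounded data of large amplitude were treated in \cite{DHWY}. Local well-posedness in $L^2_vH^s_x$ holds for $s>1$ \cite{CDP}, while for $s<1$ the solution map is not uniformly continuous \cite{CH,CGSZ}. These last results compare solutions with different data. See also \cite{CSZ1,CSZ2} for global results at low regularity, \cite{Qi} for singular data, and \cite{JSWZZ} for blow-up with very hard potentials. For general data, DiPerna and Lions \cite{DL1,DL2} constructed renormalized solutions. In the spatially homogeneous case, Wennberg \cite{Wen} found nonuniqueness among solutions whose energy increases.

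The work closest to ours is contained in two preprints of OpenAI \cite{O1,O2}. They construct two entropy solutions of the periodic hard-sphere equation from one datum with bounded velocities and finite mass, energy and entropy. The following ideas are theirs:
\begin{itemize}
\item cold jets in alternating stripes at geometric scales, with density $O(1/(t+\ell))$;
\item the splitting of the solution into cold and hot components;
\item the comparison of an unseeded approximation with a seeded one that grows by branching.
\end{itemize}
Their theorems do not address closeness to equilibrium or the threshold of regularity. Three ingredients are new here. We give the jets a slow transverse expansion and expand them to a finite collision depth, in the spirit of Wild \cite{Wild}; this is what allows nearly critical data. We replace the compactness and dilation arguments of \cite{O1} by explicit differential inequalities, which let us prescribe the size of the effect and so yield a continuum of solutions. Finally, we insert the construction in a Maxwellian background and continue it globally with pointwise bounds. In this last step the use of the relative entropy follows \cite{Guo,DHWY}. The general principle that an instability at a scale-invariant singularity produces nonuniqueness is familiar from the Navier--Stokes equations \cite{JS,ABC}.

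\subsection{Organization and notation of the paper}
Section~\ref{S2} collects estimates on the collision operator. Section~\ref{S3} defines the datum and the approximate solutions. Section~\ref{S4} treats the chain reaction on a short time interval. Section~\ref{S5} continues the approximations for all time and passes to the limit. Local existence is in the Appendix.

We write $D=\partial_t+v\cdot\nabla_x$ and $\jb v=(1+|v|^2)^{1/2}$. The ball of radius $\varrho$ about the origin is $B_\varrho$. The letters $C,c$ denote positive constants whose dependence is specified in Section~\ref{S3}.

\section{Preliminaries}\label{S2}

Let $(\Delta_j)_{j\ge-1}$ be the inhomogeneous Littlewood--Paley projections in $x$. As in \cite{DS},
\[
\|f\|_{\CL}=\sum_{j\ge-1}2^{js}\sup_v\jb v^\beta\|\Delta_jf(\cdot,v)\|_{L^2_x}.
\]
This norm is invariant under free transport. Put $A_0=\sup_v\jb v^\beta\|f\|_{L^2_x}$ and $A_1=\sup_v\jb v^\beta\|f\|_{H^1_x}$. The supremum in the $j$-th term is at most $C\min\{A_0,2^{-j}A_1\}$, so
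\begin{equation}\label{interp}
\|f\|_{\CL}\le CA_0^{1-s}A_1^s\qquad(0<s<1).
\end{equation}

We shall use the notation
\[
W=\jb v^4e^{|v|^2/4},\qquad\|f\|=\sup W|f|,\qquad\rho[f]=\int|f|\,dv,\qquad P[f]=\sup_\Pi\int_\Pi|f| .
\]
Here $\Pi$ ranges over the affine planes of $\R^3_v$. The supremum in $\|f\|$ is over $v$, and also over $x$ if $f$ depends on it. The weak form of the collision operator reads
\begin{multline}\label{weak}
\int\zeta\,\big(2Q^+(f,g)-\nu[f]g\big)\,dv\\
=\iint|v-v_*|^\gamma f(v_*)g(v)\Big(2\int\zeta(v')\,d\sigma-\zeta(v)\Big)dv_*dv .
\end{multline}
For $\zeta=\jb v^2$ the last bracket equals $\jb{v_*}^2$.

\begin{lem}\label{Lgain}
{\rm(a)} Let $W_{k,b}=\jb v^ke^{b|v|^2}$ with $k\in\{3,4\}$ and $1/4\le b\le3/8$. Then
\[
W_{k,b}|Q^+(f,g)|\le C\jb v^{-1}\|W_{k,b}f\|_\infty\|W_{k,b}g\|_\infty .
\]
{\rm(b)} We have $P[\jb\cdot^4f]\le C\|f\|$ and
\[
\jb v^4|Q^+(f,g)|\le CP[\jb\cdot^4f]\,\|g\|^{2/3}\rho[g]^{1/3}.
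\]
{\rm(c)} If $f$ is supported in $|v|\le2$, then $W|Q^+(f,g)|\le CP[f]\|g\|$. If moreover $|v|\ge4$, then $W|Q^+(f,g)|\le C\jb v^{-1}\rho[f]\|g\|$.
\end{lem}

\begin{proof}
(a) By conservation of energy,
\[
\frac{W_{k,b}(v)}{W_{k,b}(v')W_{k,b}(v'_*)}\le Ce^{-b|v_*|^2}\big(\jb{v'}^{-k}+\jb{v'_*}^{-k}\big).
\]
The part of any sphere inside $B_\varrho$ has area at most $4\pi\varrho^2$. Hence $\int\jb{v'}^{-k}d\sigma\le C\jb{v-v_*}^{-2}$. Integration in $v_*$ gives the bound $C\jb v^{\gamma-2}$.

(b) Let $\Pi(v,v')$ be the plane through $v$ orthogonal to $v-v'$. Carleman's formula (see \cite{V}) states that
\[
Q^+(f,g)(v)=c\int\frac{f(v')}{|v-v'|}\int_{\Pi(v,v')}|v'-v'_*|^{\gamma-1}g(v'_*)\,dv'_*\,dv'.
\]
Since $|v'-v'_*|\ge|v-v'|$, we get
\begin{equation}\label{carl}
|Q^+(f,g)(v)|\le C\int\frac{|f(v')|}{|v-v'|^{2-\gamma}}\Big(\int_{\Pi(v,v')}|g|\Big)dv',
\end{equation}
and the same with $f$ and $g$ exchanged. Use the exchanged form and $\jb v\le\jb{v'}\jb{v'_*}$. By H\"older's inequality,
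\[
\int\frac{\jb{v'}^4|g(v')|}{|v-v'|^{2-\gamma}}dv'\le\rho[g]^{1/3}\Big(\int\frac{\jb{v'}^6|g(v')|}{|v-v'|^{3-3\gamma/2}}dv'\Big)^{2/3}\le C\rho[g]^{1/3}\|g\|^{2/3}.
\]
The bound on $P$ is clear.

(c) Suppose that one of $v',v'_*$ has modulus at most $2$, and call the other $z$. Then $|v_*|\ge|v-z|-2$, so $|v|^2\le|z|^2+8-|v-z|^2/2$. Therefore $W(v)\le CW(z)e^{-|v-z|^2/8}$. The first bound now follows from the exchanged form of \eqref{carl}, and the second from \eqref{carl} itself.
\end{proof}

H\"older's inequality with exponents $6/5$ and $6$ gives the dispersion estimate
\begin{equation}\label{disp}
\int\jb v^{-4}\varrho(x-\tau v)^{1/3}\,dv\le C\tau^{-1/2}\|\varrho\|_{L^2}^{1/3}\qquad(\varrho\ge0,\ \tau>0).
\end{equation}

The last lemma says that a collision with a slow particle usually produces velocities which are transverse to the plane $v_3=0$.

\begin{lem}\label{Lscat}
Let $L\ge30$, $0<\eta\le1/L$ and $\cV=\{|v|\le30,\ |v_3|\ge\eta\}$. Suppose $|v_*|\le2$ and $|v-v_*|\ge200\eta$. Then $\int1_\cV(v')\,d\sigma$ is at least $0.98$ if $|v|\le30$, and at least $L^{-2}$ if $|v|\le L$.
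\end{lem}

\begin{proof}
The point $v'$ is uniformly distributed on a sphere of diameter $d=|v-v_*|$ through $v_*$. By Archimedes' theorem, the slab $|v'_3|<\eta$ has probability at most $2\eta/d\le0.01$. By the same theorem, $|v'|^2$ is uniformly distributed on an interval of length $|v-v_*||v+v_*|$, and this interval lies below $|v|^2+4$.

If $|v|\le29$, then $|v'|\le30$ always. If $29\le|v|\le30$, then $|v'|>30$ has probability at most $4/27^2<0.01$. This proves the first claim. If $30\le|v|\le L$, the cap $|v'-v_*|\le20$ lies in $B_{30}$ and has probability $400/d^2$. Removing the slab leaves at least $(400-2\eta d)/d^2\ge L^{-2}$.
\end{proof}

\section{Initial datum and approximate solutions}\label{S3}

We may assume $s>0$. Fix $0<\delta\le1/8$ with $4\delta<\min\{1/2-s,\ 3/p-1\}$, and put $\alpha=\gamma\delta/3$. For a large number $K$ set
\[
L=K^2,\qquad\eta=K^{-2/\gamma},\qquad\kappa=\eta K^{-2},\qquad R=\kappa^{-2/\alpha},\qquad\Theta=K^2+30 .
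\]
Note that $R$ is a fixed power of $K$. Fix an integer $N$ with $2\alpha N\ge\Theta+3$. For a large integer $n_0$ set
\[
\ell_n=R^{-n}\quad(n\ge n_0),\qquad t_0=\ell_{n_0},\qquad t_1=t_0^{1/4},\qquad r=t_0^{1/8}.
\]

We first take $K$ large, depending only on $\gamma$ and $\delta$. We then take $n_0$ large, depending on all the other choices. The constants $C,c$ may depend on $\gamma,s,p,\beta,\delta,K,N$. They never depend on $n_0$, nor on the parameters $m,a,\lambda$ introduced below. The constant $C_0$ is absolute. The symbol $o(1)$ denotes a quantity which tends to $0$ as $n_0\to\infty$, uniformly in all other variables.

Choose smooth functions as follows.
\begin{itemize}
\item $0\le\psi\le1$ is supported in $B_{400}$ and equals $1$ on $B_{200}$.
\item $\chi\ge0$ is supported in $B_1$ and has integral $1$.
\item $0\le\phi_+\le1$ is $1$-periodic on $\R$, is supported in $[0.1,0.4]+\mathbb Z$, and equals $1$ on $[0.15,0.35]$. We put $\phi_-=\phi_+(\cdot-1/2)$.
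\end{itemize}

The jets are indexed by $\iota=(n,\pm)$ with $n\ge n_0$. When $\iota$ is fixed we write
\[
\ell=\ell_n,\qquad\vartheta=\ell^\delta,\qquad T_1=T_2=1000\ell,\qquad T_3=T=\ell^{1-\alpha}.
\]
Thus $T_i\le T$ and $\vartheta^\gamma=\ell^{3\alpha}$. The Lagrangian coordinate and the velocity field of the jet are
\[
X_i(t,x)=\frac{(x\mp te_1)_i}{1+t/T_i},\qquad u_i(t,x)=(\pm e_1)_i+\frac{X_i}{T_i}.
\]
We define
\begin{equation}\label{jet}
J^{in}_\iota(x,v)=\frac K\ell\,\psi\Big(\frac x\ell\Big)\phi_\pm\Big(\frac{x_3}{\kappa\ell}\Big)\,\vartheta^{-3}\chi\Big(\frac{v-u(0,x)}\vartheta\Big),
\end{equation}
and we let $J^{fr}_\iota(t,x,v)=J^{in}_\iota(x-tv,v)$ be its free evolution. The datum is
\begin{equation}\label{datum}
F_0=E^{in}+\sum_\iota J^{in}_\iota,\qquad E^{in}=\big(1-\psi(x/r)\big)M .
\end{equation}

\begin{lem}\label{Ldatum}
The datum \eqref{datum} is smooth for $x\ne0$ and equals $M$ for $|x|\ge400r$. The left side of \eqref{small} is $o(1)$.
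\end{lem}

\begin{proof}
The jet $J^{in}_\iota$ is supported in $\{\kappa\ell/10\le|x|\le400\ell,\ |v|\le2\}$. It is bounded by $C\ell^{-1}\vartheta^{-3}$, and its $x$-gradient by $C\ell^{-2}\vartheta^{-4}$. By \eqref{interp}, its contribution to the first norm is at most $C\ell^{1/2-s-4\delta}$. It contributes at most $C\ell^{3/p-1-3\delta}$ to the second norm and $C\ell^2|\log\ell|$ to the entropy. These are positive powers of $\ell$, so they sum to $o(1)$. The hole contributes at most $C(r^{3/2-s}+r)$.
\end{proof}

Fix an integer $m>n_0$ and a number $a\ge0$. We keep only the jets with $n\le m$ and start at time $\ell_m$. We look for
\[
F=J+E+w,\qquad J=\sum_\iota J_\iota,\qquad J_\iota=\sum_{k=0}^NJ^k_\iota .
\]
Here $J^k_\iota$ collects the collision histories of depth $k$ inside the jet $\iota$, the function $E$ is the exterior gas, and $w$ contains everything else. Put
\begin{gather*}
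\tilde w=\min\{w,W^{-1}\},\qquad\fn=\nu[J+E+\tilde w],\\
S^k_\iota=\sum_{\max(i,j)=k-1}Q^+(J^i_\iota,J^j_\iota),\qquad S=\sum_\iota S^{N+1}_\iota,
\end{gather*}
with $S^0_\iota=0$. The approximate system is
\begin{equation}\label{sys}
\left\{\begin{aligned}
(D+\fn)J^k_\iota&=S^k_\iota\qquad(0\le k\le N),\\
(D+\fn)E&=Q^+(E,E),\\
(D+\fn)w&=Q^+(2J+2E+\tilde w,w)+S+2Q^+(J,E).
\end{aligned}\right.
\end{equation}
Its data at $t=\ell_m$ are
\[
J^0_\iota=J^{fr}_\iota,\qquad J^k_\iota=0\ \ (k\ge1),\qquad E=E^{in},\qquad w=a\,\chi(x/\ell_m)\chi(v-2e_3).
\]
By the Appendix, there is a unique nonnegative solution as long as the norms $\|\cdot\|$ of its components stay bounded.

The next lemma uses nothing about $\fn$ except its sign.

\begin{lem}\label{Ljets}
At each time the $J_\iota$ have pairwise disjoint supports in $x$. On the support of $J_\iota$,
\begin{equation}\label{supp}
|v\mp e_1|\le\tfrac12,\qquad|v_3|<\eta,\qquad|x|\le401\ell+2t .
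\end{equation}
There is a function $\bar J\ge J$, independent of $m$ and $a$ and supported in $|v|\le2$, such that
\begin{gather}
\rho[\bar J]\le\frac{C_0K}{t+|x|},\qquad\int_{t_0}^\infty\sup_x\rho[\bar J]\,dt\le C,\label{dens}\\
P[\bar J]+\rho[\bar J]\le Ct_0^{3/4}t^{-2},\label{plane}\\
\|\bar J(t)\|_{L^1\cap L^p}+|\operatorname{supp}\bar J(t)|=o(1).\label{JLp}
\end{gather}
Moreover,
\begin{equation}\label{resid}
\|S(t)\|\le C\min\{t,t_0\}^\Theta .
\end{equation}
\end{lem}

\begin{proof}
Fix $\iota$, and put
\[
\xi=v-u(t,x),\qquad\omega(t)=\frac T{t+T},\qquad\mu(t)=\ell^{3\alpha-1}\min\{t,T\}.
\]
Then $\mu(t)\le\min\{t,\ell\}^{2\alpha}\le1$. Along a free trajectory,
\[
\dot\xi_i=-\frac{\xi_i}{t+T_i},\qquad\dot X_i=\frac{\xi_i}{1+t/T_i}.
\]
Hence $|\xi|/\omega$ does not increase, and $|\dot X|\le\omega|\xi|$. Also
\begin{equation}\label{free}
x-tv=X-t\xi,\qquad v_i-u_i(0,x-tv)=(1+t/T_i)\xi_i .
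\end{equation}
Let $\Omega$ be the $x$-support of $J^{in}_\iota$, and define
\[
\mathcal S^k=\big\{|\xi|\le2^k\vartheta\omega,\ \operatorname{dist}(X,\Omega)\le2^{k+1}\vartheta T\big\}.
\]
We claim that
\begin{equation}\label{wild}
J^k_\iota\le C\ell^{-1}\vartheta^{-3}\mu^k\,1_{\mathcal S^k}\qquad(0\le k\le N).
\end{equation}

For $k=0$ this follows from $J^0_\iota\le J^{fr}_\iota$ and $\int_0^\infty\omega^2dt=T$. Suppose it holds up to $k-1$. By conservation of energy in the frame moving with $u$, a collision contributing to $S^k_\iota$ has $|v-u|,|v_*-u|\le2^k\vartheta\omega$. Therefore
\begin{equation}\label{Sk}
S^k_\iota\le C\ell^{-2}\vartheta^{-6}\mu^{k-1}(\vartheta\omega)^{3+\gamma}\le C\ell^{-1}\vartheta^{-3}\mu^{k-1}\,\ell^{3\alpha-1}\omega^3 .
\end{equation}
The subsequent free flight preserves $|\xi|\le2^k\vartheta\omega$ and moves $X$ by at most $2^k\vartheta T$. Since $\int_0^t\omega^3d\tau\le\min\{t,T\}$, Duhamel's formula gives \eqref{wild} for $k$.

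Because $\delta>\alpha$, we have $2^{N+1}\vartheta T\le\kappa\ell/20$. On $\mathcal S^N$ it follows that $|X|\le401\ell$. This gives \eqref{supp}, since $x=X+tu$. It also follows that $X_3/(\kappa\ell)$ lies in $[0.05,0.45]+\mathbb Z$ for the sign $+$, and in $[0.55,0.95]+\mathbb Z$ for the sign $-$. The function $X_3$ is the same for both signs, so the two jets of one scale are disjoint. Finally,
\[
0.05\,\kappa\,(\ell+t\ell^\alpha)\le|x_3|\le401(\ell+t\ell^\alpha)\qquad\text{on }\mathcal S^N .
\]
As $401R^{-\alpha}=401\kappa^2<0.05\kappa$, jets of different scales are disjoint too.

Let $\bar J_\iota$ be the sum of $J^{fr}_\iota$ and the right sides of \eqref{wild} for $1\le k\le N$. Let $\bar J=\sum\bar J_\iota$, the sum being over all $n\ge n_0$. Its terms have disjoint $x$-supports. By \eqref{free} and \eqref{wild},
\[
\rho[\bar J_\iota]\le\frac K\ell\Big(1+\frac t{1000\ell}\Big)^{-2}+C\ell^\alpha\,\frac{\omega^2}{t+T}.
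\]
Since $C\ell^\alpha\le1$, this and \eqref{supp} give the first bound in \eqref{dens}. The integral of the right side over $(t_0,\infty)$ is at most $C(\ell/t_0+\ell^\alpha)$, which gives the second.

Next,
\[
P[\bar J_\iota]+\rho[\bar J_\iota]\le C\ell^{-1}\vartheta^{-1}\omega^2\le C\ell^{1-2\alpha-\delta}t^{-2},
\]
which gives \eqref{plane}. At a fixed time, the measure of $\mathcal S^N$ is at most
\[
C\ell^3(\vartheta\omega)^3\prod_i(1+t/T_i)\le C\ell^{3-2\alpha}.
\]
Hence $\|\bar J_\iota\|_{L^1\cap L^p}\le C\ell^{3/p-1-4\delta}$, and \eqref{JLp} follows. Lastly, \eqref{Sk} holds for $k=N+1$ as well. It gives $S^{N+1}_\iota\le C\ell^{-3}\mu^N\le C\min\{t,\ell\}^\Theta$, which is \eqref{resid}.
\end{proof}

Since the jets are disjoint, $Q^+(J,J)=\sum_\iota Q^+(J_\iota,J_\iota)$. Adding the equations in \eqref{sys}, we see that \emph{$F$ solves the Boltzmann equation as long as $\|w\|\le1$.}

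\begin{lem}\label{Lext}
For $\ell_m\le t\le t_1$ we have $WE\le Ce^{-(r-|x|)_+/t}$. Consequently $\Sigma=S+2Q^+(J,E)$ satisfies
\begin{equation}\label{noise}
\|\Sigma(t)\|+\iint\jb v^2\Sigma(t)\,dxdv\le Ct^\Theta .
\end{equation}
\end{lem}

\begin{proof}
Fix $t$. For $\ell_m\le\tau\le t$ put
\[
\Psi=\jb v^4\exp\Big\{\Big(\frac38-\frac\tau{8t}\Big)|v|^2+\frac{(r-|x|)_+}t\Big\}.
\]
Then $(\partial_\tau+v\cdot\nabla_x)\log\Psi\le(|v|-|v|^2/8)/t\le2/t$. Also $\Psi E^{in}\le C$, because $E^{in}$ vanishes on $B_r$. The spatial factor in $\Psi$ is at least $1$, so Lemma~\ref{Lgain}(a) gives $\Psi Q^+(f,f)\le C(\sup\Psi f)^2$.

With $\fn$ frozen, $E$ is the limit of its Picard iterates $E_j$. The quantities $y_j=\sup_{\tau\le t}\sup\Psi E_j$ satisfy $y_{j+1}\le C+Cty_j^2$. Since $t\le t_1$ is small, $y_j\le C$ for all $j$. Taking $\tau=t$ gives the first claim.

For $t\le t_1$ the jets lie in $B_{r/2}$, by \eqref{supp}. Since $r\ge\sqrt t$,
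\begin{equation}\label{Etiny}
WE\le Ce^{-1/(2\sqrt t)}\qquad\text{on }B_{r/2}.
\end{equation}
Now \eqref{noise} follows from Lemma~\ref{Lgain}(c), \eqref{plane} and \eqref{resid}.
\end{proof}

For fixed $m$, the functions $J$, $E$ and $\tilde w$ are thus bounded in $\|\cdot\|$ on $[\ell_m,t_1]$. By Lemma~\ref{Lgain}(a), $\|w\|$ grows at most exponentially. Hence \eqref{sys} is solvable on $[\ell_m,t_1]$ for every $a\ge0$.

\section{Solutions for short time}\label{S4}

With $\cV$ as in Lemma~\ref{Lscat}, define
\[
h(t,x,v)=h_0(t,x)1_\cV(v),\qquad h_0=\min\big\{1,(60t/|x|)^K\big\}.
\]
For $v\in\cV$ we have
\begin{equation}\label{Dh}
Dh=0\ \text{ if }|x|<60t,\qquad Dh\ge\frac K{2t}h\ \text{ if }|x|>60t .
\end{equation}
By \eqref{supp}, $hJ=0$. We follow three quantities:
\begin{gather*}
\cN(t)=\iint hw\,dxdv,\qquad\cE(t)=\iint\jb v^2w\,dxdv,\\
\cC(t)=\int_{\mathcal A}|v-v_*|^\gamma J(v_*)w(v)\,dv_*dvdx,
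\end{gather*}
where $\mathcal A=\{|x|\le Lt,\ |v|\le L,\ |v-v_*|\ge200\eta\}$. They are finite, by the Appendix.

The first lemma shows that the energy of $w$ grows appreciably only through the collisions counted by $\cC$, and that these collisions also increase $\cN$.

\begin{lem}\label{Lode}
For every $a\ge0$ and almost every $t\in[\ell_m,t_1]$,
\begin{align}
\cN'&\ge-\cN/t+c\,\cC,\label{N1}\\
\cE'&\le\cE/t+5\,\cC+Ct^\Theta,\label{E1}\\
\cE'&\le\big(15\sup_x\rho[J]+C\big)\cE+Ct^\Theta.\label{E2}
\end{align}
\end{lem}

\begin{proof}
Let $\zeta(t,x,v)\ge0$ be bounded, Lipschitz in $(t,x)$, and supported in $v\in\cV$. Put
\[
\mathcal K\zeta=\int_{|v-v_*|\ge200\eta}|v-v_*|^\gamma J(v_*)\Big(2\int\zeta(v')\,d\sigma-\zeta(v)\Big)dv_* .
\]
We test the equation of $w$ with $\zeta$ and use \eqref{weak}. We drop $\Sigma$, the gain terms involving $E$ or $\tilde w$, and the gain from collisions with $|v-v_*|<200\eta$. By \eqref{dens}, the corresponding loss rate on $\cV$ is at most
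\[
\nu[E+\tilde w]+(200\eta)^\gamma\rho[J]\le C+\frac{200C_0}{Kt}\le\frac1t .
\]
Therefore
\begin{equation}\label{test}
\frac d{dt}\iint\zeta w\ge\iint w\,(D\zeta+\mathcal K\zeta)-\frac1t\iint\zeta w .
\end{equation}
Take $\zeta=h$. Then $Dh\ge0$. By Lemma~\ref{Lscat}, the bracket in $\mathcal Kh$ is nonnegative, and on $\mathcal A$ it is at least $L^{-2}(60/L)^K$. This proves \eqref{N1}.

Testing with $\jb v^2$ and using \eqref{weak} and \eqref{noise}, we find
\[
\cE'\le\int|v-v_*|^\gamma\jb{v_*}^2(J+E+\tilde w)(v_*)\,w(v)\,dv_*dvdx+Ct^\Theta .
\]
The part with $E+\tilde w$ is at most $C\cE$. On the support of $J$ we have $\jb{v_*}^2\le5$ and $|v-v_*|^\gamma\le3\jb v$. This gives \eqref{E2}.

Outside $\mathcal A$ one of three things happens. Either $|v-v_*|^\gamma\le200K^{-2}$, or $\jb v\le K^{-2}\jb v^2$, or $\rho[J]\le C_0/(Kt)$. By \eqref{dens}, the part with $J$ outside $\mathcal A$ is therefore at most $1030\,C_0\,\cE/(Kt)$. For large $K$ and $n_0$ this gives \eqref{E1}.
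\end{proof}

The second lemma is the chain reaction. It holds for every distribution of strays.

\begin{lem}\label{Lgrow}
For every $a\ge0$ and $\ell_m\le\tau\le t\le t_0$, we have $\cN(\tau)\le C(\tau/t)^{30}\cN(t)$.
\end{lem}

\begin{proof}
Fix $n_0<n\le m$, write $\ell=\ell_n$, and let $\ell\le t\le2\ell$. Put $I_+=[0.2,0.3]+\mathbb Z$ and $I_-=I_++1/2$. We first show that
\begin{equation}\label{lower}
\rho[J^0_{n,\pm}](t,x)\ge\frac K{4\ell}\qquad\text{if }|x|\le120\ell\text{ and }\frac{x_3}{\kappa\ell}\in I_\pm .
\end{equation}
By \eqref{free}, the factor $\chi$ in $J^{fr}_\iota$ vanishes unless $|\xi|\le\vartheta$. In that case $|x-tv|\le200\ell$ and $|tv_3|\le C\ell^{1+\alpha}\le\kappa\ell/20$. So the two spatial factors in \eqref{jet} equal $1$, and
\[
\rho[J^{fr}_\iota]=\frac K\ell\prod_i(1+t/T_i)^{-1}\ge\frac K{2\ell}.
\]
A trajectory in the support of $J^{fr}_\iota$ meets no other jet. By \eqref{wild}, $\fn\le C\ell^{-1}\vartheta^\gamma+C$ along it. The integral of $\fn$ up to time $2\ell$ is thus at most $C\ell^{3\alpha}\le\log2$. This proves \eqref{lower}.

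Let $\varphi(\cdot,v)$ be the indicator function of $I_-$ if $v_1\ge0$, and of $I_+$ if $v_1<0$. It has mean $1/10$. By \eqref{supp}, the jet selected in this way has $|v-v_*|\ge1/2$. Hence, with $y=x_3/(\kappa\ell)$,
\begin{equation}\label{rate}
\int_{|v-v_*|\ge200\eta}|v-v_*|^\gamma J(v_*)\,dv_*\ge\frac K{8\ell}\varphi(y,v)\qquad\text{for }|x|\le120\ell .
\end{equation}

We average this rate over the layers by means of a corrector. Put
\[
\Phi(y,v)=\int_0^y\Big(\varphi(z,v)-\frac1{10}\Big)dz,\qquad\zeta=h\,\exp\Big(-\frac{K\kappa}{10v_3}\Phi(y,v)\Big).
\]
Since $|\Phi|\le1$ and $|v_3|\ge\eta$ on $\cV$, the exponent is at most $1/(10K)$ in modulus. So $0.99h\le\zeta\le1.01h$. For $v\in\cV$,
\[
\frac{D\zeta}\zeta=\frac{Dh}h-\frac K{10\ell}\Big(\varphi-\frac1{10}\Big).
\]
By Lemma~\ref{Lscat}, for $v\in\cV$ the bracket in $\mathcal K\zeta$ is at least
\[
(2\cdot0.98\cdot0.99-1.01)h_0\ge0.9\,\zeta .
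\]
For $v\notin\cV$ it is nonnegative.

If $|x|<60t$, then \eqref{rate} gives $\mathcal K\zeta\ge K\varphi\zeta/(10\ell)$. If $|x|>60t$, then \eqref{Dh} gives $Dh\ge Kh/(4\ell)$. In both cases
\[
D\zeta+\mathcal K\zeta\ge\frac K{100\ell}\,\zeta .
\]
By \eqref{test}, $\cN(2\ell)\ge\frac12e^{K/100-1}\cN(\ell)$.

By \eqref{N1}, the function $t\,\cN(t)$ is nondecreasing. Therefore
\[
\cN(\ell_{n-1})\ge R^{-1}e^{K/100-1}\cN(\ell_n)\ge R^{30}\cN(\ell_n).
\]
The last step holds for large $K$ because $R$ is a power of $K$. Iterating, and using the monotonicity of $t\,\cN(t)$ between consecutive times $\ell_n$, we obtain the lemma.
\end{proof}

We can now prescribe the effect of the seed.

\begin{prop}\label{Pshort}
For every $\lambda\in[1,2]$ and $m>n_0$ there is $a\in(0,C\ell_m^{27}]$ such that
\begin{equation}\label{value}
\iint h(t_0)F(t_0)\,dxdv=\lambda t_0^{30},
\end{equation}
and such that, for $\ell_m\le t\le t_1$,
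\begin{equation}\label{wb}
\cE(t)\le Ct^{30},\qquad\|w(t)\|\le Ct^3 .
\end{equation}
In particular $\|w\|\le1$, and $F$ solves the Boltzmann equation on $[\ell_m,t_1]$.
\end{prop}

\begin{proof}
\emph{Step 1. Choice of $a$.} The left side of \eqref{value} equals $\cN(t_0)+\iint hE(t_0)$. It is continuous in $a$, by the Appendix. By \eqref{Etiny} and the decay of $h_0$,
\[
\iint hE(t_0)\le Ce^{-1/(2\sqrt{t_0})}+Ct_0^Kr^{3-K}\le Ct_0^{31}.
\]
If $a=0$, then \eqref{E2} and \eqref{dens} give $\cE'\le K^2\cE/t+Ct^\Theta$ with $\cE(\ell_m)=0$. Since $\Theta=K^2+30$, it follows that $\cN(t_0)\le\cE(t_0)\le Ct_0^{31}$. So for $a=0$ the left side of \eqref{value} is less than $t_0^{30}$.

On the other hand $\cN(\ell_m)=a\ell_m^3$, and hence $\cN(t_0)\ge a\ell_m^4/t_0\to\infty$ as $a\to\infty$. By the intermediate value theorem, \eqref{value} holds for some $a>0$.

\emph{Step 2. The energy.} For this $a$ we have $\cN(t_0)\le2t_0^{30}$. Lemma~\ref{Lgrow} gives $\cN(t)\le Ct^{30}$ on $[\ell_m,t_0]$. In particular $a\le C\ell_m^{27}$ and $\cE(\ell_m)\le C\ell_m^{30}$. By \eqref{N1} and \eqref{E1},
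\[
\frac{c\,\cC}t\le\Big(\frac\cN t\Big)'+\frac{2\cN}{t^2},\qquad\Big(\frac\cE t\Big)'\le\frac{5\,\cC}t+Ct^{\Theta-1}.
\]
Integrating both inequalities, we get $\cE(t)\le Ct^{30}$ for $t\le t_0$. The bound extends to $[t_0,t_1]$ by \eqref{E2} and the second estimate in \eqref{dens}.

\emph{Step 3. The pointwise bound.} Let $Z=\sup_{\ell_m\le t\le t_1}t^{-3}\|w(t)\|$, which is finite. Put $\mathcal G=Q^+(2J+2E+\tilde w,w)$. Dropping the damping and using \eqref{noise}, we have
\begin{equation}\label{duh}
w(t,x,v)\le Ct^{27}W^{-1}+\int_{\ell_m}^t\mathcal G(\tau,x-(t-\tau)v,v)\,d\tau .
\end{equation}
By Lemma~\ref{Lgain}(b) and \eqref{plane},
\begin{equation}\label{G}
\mathcal G(\tau)\le C\jb v^{-4}\tau^{-2}\|w(\tau)\|^{2/3}\rho[w(\tau)]^{1/3}.
\end{equation}
We integrate \eqref{duh} in $v$, and use \eqref{disp} together with $\|\rho[w]\|_{L^2}^2\le C\|w\|\,\cE$. This gives
\[
\rho[w(t)]\le Ct^{27}+C\int_0^t\tau^{-2}(t-\tau)^{-1/2}(Z\tau^3)^{5/6}\tau^5\,d\tau\le C(1+Z)^{5/6}t^6 .
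\]
Let $V\ge4$. Inserting the last bound in \eqref{G} and \eqref{duh}, we obtain
\[
Ww\le C_V(1+Z)^{17/18}t^3\qquad\text{for }|v|\le V .
\]
For $|v|\ge V$, Lemma~\ref{Lgain}(a),(c) and \eqref{dens} give $W\mathcal G\le CV^{-1}\tau^{-1}\|w(\tau)\|$. So
\[
Ww\le Ct^{27}+CV^{-1}Zt^3\qquad\text{for }|v|\ge V .
\]
Fix $V$ with $CV^{-1}\le1/2$. Then $Z\le C(1+Z)^{17/18}+Z/2$, and hence $Z\le C$.
\end{proof}

\section{Solutions for all time}\label{S5}

From now on $a$ is the value given by Proposition~\ref{Pshort}. Beyond $t_1$ we continue the solution by solving \eqref{sys} with $\tilde w$ replaced by $w$. Lemma~\ref{Ljets} remains valid, and $F$ remains a bounded solution of the Boltzmann equation. Put $G=E+w$ and $g=G-M$. Then
\begin{equation}\label{Geq}
DG+\nu[F]G=Q^+(G,G)+\Sigma_1,\qquad\Sigma_1=2Q^+(J,G)+S .
\end{equation}

\begin{prop}\label{Pglob}
The solution exists for all $t\ge\ell_m$. It satisfies $\|G(t)\|\le3\|M\|+2$, and $\|\jb v^kg(t)\|_{L^2}=o(1)$ for each fixed $k$.
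\end{prop}

\begin{proof}
Suppose that $\|G\|\le3\|M\|+3$ on an interval $[\ell_m,t_*]$. We show that $\|G\|\le3\|M\|+2$ there, with all estimates uniform in $t_*$. By \eqref{Geq} and Lemma~\ref{Lgain}(a), $\|G\|$ increases at a locally bounded rate, so this improvement yields global existence.

\emph{Step 1. The jets act as a small force.} We claim that
\begin{equation}\label{force}
\|\Sigma_1\|+\|\rho[J]\,G\|=o(1).
\end{equation}
For $t\le t_1$, \eqref{Etiny} and \eqref{wb} give $WG\le Ct^3$ on the $x$-support of $J$, while $P[J]+\rho[J]\le Ct^{-2}$. For $t\ge t_1$, \eqref{plane} gives $P[J]+\rho[J]\le Ct_0^{1/4}$. In both cases \eqref{force} follows from Lemma~\ref{Lgain}(c) and \eqref{resid}.

\emph{Step 2. The entropy.} At time $\ell_m$ the jets and the seed lie in the hole and have disjoint supports. The entropy of each jet is invariant under free transport. As in Lemma~\ref{Ldatum} we get $\mathscr H(F(\ell_m))=o(1)$, and also
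\begin{equation}\label{Hconv}
\mathscr H(F(\ell_m))\to\mathscr H(F_0)\qquad\text{as }m\to\infty .
\end{equation}
By the entropy inequality in the Appendix, $\mathscr H(F(t))=o(1)$. Outside the support of $\bar J$ we have $F=G$, and there
\[
\jb v^{2k}g^2\le C_k\big(\sqrt F-\sqrt M\big)^2\le C_k\Big(F\log\frac FM-F+M\Big).
\]
The support of $\bar J(t)$ has measure $o(1)$, and $\jb v^kg$ is bounded. Therefore $\|\jb v^kg\|_{L^2}=o(1)$. In particular $\|\rho[g]\|_{L^2}=o(1)$.

\emph{Step 3. The density.} Put $t_2=\sqrt r$. We claim that $\sup_x\rho[g]=o(1)$ for $t\ge t_2$. By \eqref{Geq},
\[
Dg+\nu[G]g=Q^+(2M+g,g)-M\nu[g]+\Sigma_1-\nu[J]G .
\]
H\"older's inequality gives $|\nu[g]|\le C\jb v^\gamma\rho[g]^{1/3}$. Together with Lemma~\ref{Lgain}(b) and \eqref{force}, this bounds the right side in modulus by
\[
\jb v^{-4}\big(C\rho[g]^{1/3}+o(1)\big).
\]
Since $\nu[M]\ge c\jb v^\gamma$, there is also a constant $c_1>0$ such that $\rho[g]\le c_1$ implies $\nu[G]\ge\nu[M]/2\ge c$.

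Let $t\ge t_2$, and suppose that $\rho[g]\le c_1$ during $[t_2,t-1]$. This is vacuous if $t<t_2+1$. As $\nu[G]\ge0$ always, the damping factor between times $\tau$ and $t$ is then at most $Ce^{-c(t-\tau)}$. The function $g(\ell_m)$ is bounded and supported in $|x|\le400r$. Duhamel's formula, \eqref{disp} and Step 2 give
\[
\rho[g(t)]\le\frac{Cr^3}{(t-\ell_m)^3}+o(1)\int_{\ell_m}^te^{-c(t-\tau)}\big(1+(t-\tau)^{-1/2}\big)d\tau=o(1).
\]
For large $n_0$ this is at most $c_1$. The claim follows by induction over time intervals of length $1$.

\emph{Step 4. The pointwise bound.} For $t\le t_2$, \eqref{Geq}, \eqref{force} and Lemma~\ref{Lgain}(a) give
\[
\|G(t)\|\le\|G(\ell_m)\|+Ct_2\le\|M\|+1 .
\]
For $t\ge t_2$ we write $Q^+(G,G)=\nu[M]M+Q^+(2M+g,g)$. By Lemma~\ref{Lgain}(a),(b) and Step 3,
\[
W|Q^+(2M+g,g)|\le C\min\big\{\jb v^{-1},\,W\rho[g]^{1/3}\big\}=o(1).
\]
Moreover $\nu[F]\ge\nu[G]\ge\nu[M]/2\ge c$. Duhamel's formula for \eqref{Geq} now gives
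\[
\|G(t)\|\le\|G(t_2)\|+2\|M\|+o(1)\le3\|M\|+2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Fix $n_0$ so large that everything above holds, that $400r<\varepsilon$, and that the $o(1)$ terms needed for \eqref{small} and (ii) are below $\varepsilon$. By Lemma~\ref{Ldatum}, the datum \eqref{datum} has the stated properties. Fix $\lambda\in[1,2]$, and let $F^m$ be the solutions constructed above. They satisfy
\[
0\le F^m\le\bar F:=\bar J+CW^{-1},\qquad\int\jb v^k\bar F\,dv\le C_k\Big(1+\frac1{t+|x|}\Big).
\]
The function $(t+|x|)^{-2}$ is locally integrable. Hence $\jb v^kQ^+(\bar F,\bar F)$ and $\jb v^k\nu[\bar F]\bar F$ are integrable on $(0,t)\times B\times\R^3$ for every $k$, $t$ and ball $B$.

We first examine the data. By \eqref{interp}, the norms of the seed in \eqref{small} tend to $0$ as $m\to\infty$, because $a\le C\ell_m^{27}$. For each $\iota$, $J^{fr}_\iota(\ell_m)\to J^{in}_\iota$ in these norms. The norms are invariant under free transport and summable in $\iota$. By dominated convergence, the smooth functions $f_0^m=M^{-1/2}(F^m(\ell_m)-M)$ converge to $f_0$ in both norms.

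By the domination, the functions $t\mapsto F^m(t,x+tv,v)$ are equicontinuous in $L^1_{loc}$, uniformly up to their initial times. So a subsequence converges weakly in $L^1_{loc}$, for every $t>0$, to a function $F_\lambda\le\bar F$.

Both $F^m$ and $DF^m$ are dominated by fixed locally integrable functions. The averaging lemma \cite{GLPS} states that in this situation $\int F^m\zeta(v)\,dv$ is relatively compact in $L^1_{loc}((0,\infty)\times\R^3)$ for each $\zeta\in C^\infty_c$. These averages are also locally bounded. Hence $F^m(v)F^m(v_*)$ converges to $F_\lambda(v)F_\lambda(v_*)$ when tested against tensor products. By domination it then converges weakly in $L^1$, locally in $(t,x)$ and with any polynomial weight in $(v,v_*)$.

Consequently both collision terms pass to the limit, and $F_\lambda$ satisfies the equation and Duhamel's formula with datum $F_0$. As its collision terms are locally integrable up to $t=0$, it belongs to $C([0,\infty);L^1_{loc})$. Thus $F_\lambda$ is a global solution.

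The shifted solutions $F^m(\cdot+\ell_m)$ prove (iii). Property (i) follows from the entropy inequality for $F^m$, from \eqref{Hconv}, and from the weak lower semicontinuity of $\mathscr H$ and $\mathscr D$. These are convex in $F$ and in $(FF_*,F'F'_*)$, respectively; compare \cite{DL2}. The second bound in (ii) follows from $F_\lambda\le\bar F$. For the first, write $F^m-M=J+g$, and use \eqref{JLp} for $J$ and Proposition~\ref{Pglob} for $g$.

Finally, $h(t_0)$ is bounded and integrable, and the $F^m(t_0)$ are uniformly bounded on its support. So \eqref{value} passes to the limit:
\[
\iint h(t_0)F_\lambda(t_0)\,dxdv=\lambda t_0^{30}.
\]
The function $h$ does not depend on $\lambda$. Therefore the $F_\lambda$ are pairwise different at time $t_0<\varepsilon$ and, by continuity, at all nearby times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Replace $E^{in}$ by $0$ in \eqref{datum} and in the data of \eqref{sys}. Then $E=0$, and Lemma~\ref{Ljets} and Section~\ref{S4} apply without change. On $[\ell_m,t_1]$ we have $F^m\le\bar J+W^{-1}$. By \eqref{JLp} and \eqref{wb}, $\|\jb v^\beta F^m(t)\|_{L^1\cap L^p}=o(1)$. The passage to the limit on $[0,t_1)$ and the separation of the solutions are as above.
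\end{proof}

\section{Appendix}

We record the local theory used for \eqref{sys}. It also applies with $w$ in place of $\tilde w$, and to the Boltzmann equation itself.

\emph{Existence and dependence on the data.} For fixed $m$, the system is a finite one of the form $(D+\fn(f))f=\mathcal R(f)$, where $\mathcal R$ is a sum of gain terms with nonnegative coefficients. Starting from $f^{(0)}=0$, define
\[
\big(D+\fn(f^{(j)})\big)f^{(j+1)}=\mathcal R(f^{(j)})
\]
with the given data. The iterates are nonnegative. By Lemma~\ref{Lgain}(a), they are bounded in $\|\cdot\|$ on a time interval which depends only on the norm of the data.

We measure differences in the weaker norm $\|f\|'=\sup\jb v^{-1}W|f|$. Truncation does not increase them, and $|\nu[f]|\le C\jb v\|f\|'$. Together with Lemma~\ref{Lgain}(a) for $k=3$, this gives
\[
\|(\fn(f)-\fn(\hat f))f\|'+\|\mathcal R(f)-\mathcal R(\hat f)\|'\le C(\|f\|+\|\hat f\|)\,\|f-\hat f\|' .
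\]
Hence the iteration converges in $\|\cdot\|'$. The solution is unique, and it continues as long as $\|f\|$ stays bounded. On any interval where solutions are uniformly bounded, they depend in a Lipschitz way on the data in $\|\cdot\|'$. Since $h(t_0)$ is integrable, the left side of \eqref{value} is continuous in $a$.

\emph{Integrability.} Put $\|f\|_1=\sup_vW\|f(\cdot,v)\|_{L^1_x}$. Lemma~\ref{Lgain}(a), applied after integration in $x$, gives $\|Q^+(f,g)\|_1\le C\|f\|\|g\|_1$. With its coefficients frozen, the equation of $w$ is linear, and its datum and source have finite norm $\|\cdot\|_1$. By Picard iteration, $\|w\|_1$ is bounded on $[\ell_m,t_1]$. This justifies the computations of Section~\ref{S4}.

In the same way, let $F$ be a bounded solution for which $\|F-M\|_1$ is initially finite. Then $\bar g=F-M$ solves
\[
(D+\nu[F])\bar g=Q^+(2M+\bar g,\bar g)-M\nu[\bar g],
\]
and so $\|\bar g\|_1$ is locally bounded in time.

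\emph{The entropy inequality.} For such an $F$ and $0<\theta<1/2$, put $F^\theta=(F+\theta M)/(1+\theta)$. Then
\[
DF^\theta=(1+\theta)\big(Q^+(F^\theta,F^\theta)-\nu[F^\theta]F^\theta\big)-\frac\theta{1+\theta}\big(2Q^+(M,\bar g)-\nu[M]\bar g-M\nu[\bar g]\big).
\]
Multiply by $\log(F^\theta/M)$, which is $O(\jb v^2+|\log\theta|)$ on compact time intervals, and integrate. All terms are integrable by the bound on $\|\bar g\|_1$. The last one contributes $O(\theta|\log\theta|)$. By convexity, $\mathscr H(F^\theta)\le\mathscr H(F)$ at the initial time. Letting $\theta\to0$ and using Fatou's lemma, we obtain
\[
\mathscr H(F(t))+\int_{\ell_m}^t\mathscr D(F)\,d\tau\le\mathscr H(F(\ell_m)).
\]

\end{document}
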